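\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\title[The sharp vorticity threshold]{The sharp vorticity threshold for the 2D primitive equations with fractional horizontal dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\dd{\,\mathrm d}
\def\ddt{\frac{\mathrm d}{\mathrm dt}}
\def\pa{\partial}
\def\La{\Lambda_h^\alpha}
\def\eps{\varepsilon}
\def\W{\mathsf W}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
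\def\cJ{\mathcal J}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\fm{\mathfrak m}
\def\tu{\widetilde u}
\def\tom{\widetilde\omega}
\def\ul{\mathrm{ul}}
\newcommand{\spow}[2]{#1^{\langle #2\rangle}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We determine the exponents $1<p<\infty$ for which the two-dimensional primitive equations with horizontal dissipation of order $1<\alpha<2$ are well-posed with hydrostatic vorticity in $L^p$. For $p\geq1/(\alpha-1)$, the endpoint included, we prove global well-posedness for data of any size, with no horizontal derivative assumed. For $p<1/(\alpha-1)$, uniqueness fails in the same solution class, without any external force. The counterexample has vorticity in the critical weak Lebesgue space.

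The positive part rests on a smoothing estimate for the vorticity that does not depend on the drift, and on an energy estimate weighted by the local enstrophy. The counterexample is a cascade of Kelvin--Helmholtz instabilities, in which the energy dissipated at each scale triggers the instability at the next larger one.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The primitive equations govern thin layers of fluid in hydrostatic balance, such as the ocean and the atmosphere at planetary scales. We study their two-dimensional version with fractional dissipation in the horizontal direction only:
\begin{equation}\label{eq:main}
\left\{\begin{aligned}
&\pa_tu+u\pa_xu+w\pa_zu+\pa_xP+\nu\La u=0,\\
&\pa_xu+\pa_zw=0,\qquad \pa_zP=0,\qquad w|_{z=0,1}=0,
\end{aligned}\right.
\end{equation}
in the channel $\Omega=\T\times(0,1)$, where $\T=\R/\Z$ and $\La=(-\pa_x^2)^{\alpha/2}$. Rescaling $u$ and $t$, we take $\nu=1$. The vertical mean of $u$ is normalized to be zero. The stream function, the vertical velocity and the hydrostatic vorticity are
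\[
\psi=\int_0^zu\dd z',\qquad w=-\pa_x\psi,\qquad \omega=\pa_zu.
\]

Without dissipation, the derivative lost in $w$ makes the system ill-posed in Sobolev spaces. This was shown by Renardy \cite{Ren} for the linearization at certain shear flows, and by Han-Kwan and Nguyen \cite{HN} for the nonlinear problem. With full viscosity, large strong solutions are global even in three dimensions, by the theorem of Cao and Titi \cite{CT}. Cao, Li, and Titi \cite{CLT} found that horizontal viscosity is enough for this.

The fractional system \eqref{eq:main} was introduced by Abdo, Lin, and Tan \cite{ALT}. They proved ill-posedness for $\alpha<1$, local well-posedness for $\alpha>1$, and global well-posedness for $\alpha\geq6/5$. Tan and Ye \cite{TY} lowered the last exponent to about $1.1108$. Lin and Tan \cite{LT} then reached every $\alpha>1$, for data satisfying
\begin{equation}\label{eq:LTdata}
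\La u_0\in L^2,\qquad \omega_0\in L^\infty,\qquad \Lambda_h^{\alpha/2}\omega_0\in L^2,\qquad \pa_z\omega_0\in L^2.
\end{equation}
They ask for the weakest assumptions under which global well-posedness holds. Strong solutions with rougher data were constructed in \cite{ALT}, with a conditional uniqueness criterion.

For the fully viscous equations, the corresponding question has a long history. In two dimensions, Bresch, Guill\'en-Gonz\'alez, Masmoudi, and Rodr\'iguez-Bellido \cite{BGMR} proved uniqueness when $\omega_0\in L^2$, and Li, Liu, Titi, and Wang \cite{LLTW} recently proved it for all Leray--Hopf solutions. In three dimensions, Liao and Tan \cite{LiaoTan} showed that Leray--Hopf solutions need not be unique.

The natural conserved scale of spaces for \eqref{eq:main} is that of the $L^p$ norms of $\omega$, all of which are nonincreasing in time. Accordingly, we set
\[
\W^p=\Bigl\{f\in L^p(\Omega):\ \int_0^1f\dd z=0,\ \pa_zf\in L^p(\Omega)\Bigr\},\qquad \|f\|_{\W^p}=\|\pa_zf\|_{L^p}.
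\]
Up to a change of the period, the equations are invariant under
\begin{equation}\label{eq:scaling}
u\longmapsto\ell^\beta u(\ell x,z,\ell^\alpha t),\qquad \beta=\alpha-1,
\end{equation}
and the norm of $\W^p$ is preserved exactly when $p$ equals
\[
p_*=\frac1{\alpha-1}.
\]
This leads to the question:
\begin{quote}
\emph{Is $p=p_*$ the threshold for global well-posedness in $\W^p$?}
\end{quote}
We show that it is, for every $1<\alpha<2$. Solutions are understood in the sense of Definition~\ref{def:sol}. They obey the natural a priori bounds, and $w$ is bounded at positive times.

\begin{theorem}\label{thm:GWP}
Let $1<\alpha<2$ and $p_*\leq p<\infty$. For every $u_0\in\W^p$, system \eqref{eq:main} has a unique global solution in $\W^p$ with initial data $u_0$. It satisfies $\|\omega(t)\|_{L^p}\leq\|\omega_0\|_{L^p}$. For every $T>0$, the map $u_0\mapsto u$ is continuous from $\W^p$ to $C([0,T];L^p)$.
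\end{theorem}

\begin{theorem}\label{thm:NU}
Let $1<\alpha<2$. There is an initial velocity $u_0$, smooth for $x\neq0$ and satisfying
\[
|\omega_0(x,z)|\leq C|x|^{-(\alpha-1)}\qquad\text{for }|x|\leq1/2,
\]
for which \eqref{eq:main} has two distinct global solutions $u$ and $\tu$. Both are solutions in $\W^p$ for every $1<p<p_*$, and they differ at a sequence of times tending to zero. Each is a limit of smooth solutions whose data converge to $u_0$ in all these spaces, and each satisfies
\begin{equation}\label{eq:typeI}
\|\omega(t)\|_{L_x^\infty L_z^{p_*}}+t^{1/\alpha}\|\pa_xu(t)\|_{L_x^\infty L_z^{p_*}}\leq Ct^{-\beta/\alpha},\qquad 0<t\leq1.
\end{equation}
\end{theorem}

Thus \eqref{eq:main} is globally well-posed in $\W^p$ if and only if $\alpha\geq1+1/p$. Theorem~\ref{thm:GWP} replaces all of \eqref{eq:LTdata} by the single condition $\omega_0\in L^{p_*}$, which allows unbounded velocities. Theorem~\ref{thm:NU} shows that $L^{p_*}$ cannot even be enlarged to $L^{p_*,\infty}$. Our uniqueness statement concerns the class of Definition~\ref{def:sol}, not arbitrary distributional solutions, and we do not treat $\alpha=2$.

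Two estimates underlie Theorem~\ref{thm:GWP}. First, the dissipation of $\|\omega\|_{L^p}$ controls $\omega$ in $L_t^{\alpha p}L_x^\infty L_z^p$, whatever the drift. This norm is critical when $p=p_*$, and it gives smoothing for large data. Second, the difference of two solutions obeys an equation with the source $(\widetilde w-w)\omega$, which requires horizontal regularity of $\omega$. For $\alpha$ close to one, the global dissipation of $\omega$ does not supply enough of it. We put the local enstrophy into the energy of the difference as a weight, in the spirit of the ghost weight of Alinhac \cite{Ali}. This produces the dissipation of $\omega$ exactly where the difference is located.

For Theorem~\ref{thm:NU}, we place long pieces of unstable shear flows at scales $\ell_1\gg\ell_2\gg\cdots$. A small correction of the data keeps all of them laminar for a long time, and this gives $u$. If instead the piece at scale $\ell_{n+1}$ breaks down early, its mean profile changes. The energy identity and the $L^1$ bound on the vorticity give this change a definite sign. The tail of the kernel of $\La$ carries it to scale $\ell_n$, where a weak decaying wave converts it into an unstable one. So an early breakdown passes from each scale to the next. Starting it at scale $\ell_N$ and letting $N\to\infty$ gives $\tu$.

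The link between instability and non-uniqueness goes back to Jia and \v Sver\'ak \cite{JS}, and was realized with forcing by Vishik \cite{Vis} and by Albritton, Bru\'e, and Colombo \cite{ABC}. Unforced examples built from separated scales are due to Coiculescu and Palasek \cite{CP} and to Liao and Tan \cite{LiaoTan}. The closest construction is the Navier--Stokes cascade of Hou, Qin, Song, and Zhang \cite{HQSZ}, in which a perturbation is amplified at each scale and hands a signed stress to the next. In our construction the flow is not controlled perturbatively after a breakdown; only monotone quantities are used there.

Section~\ref{sec:prelim} contains the a priori bounds and the notion of solution. Section~\ref{sec:GWP} proves Theorem~\ref{thm:GWP}. Section~\ref{sec:linear} develops the linear theory of the shear flows, and Section~\ref{sec:cascade} proves Theorem~\ref{thm:NU}.

\subsection*{Notations}
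Always $1<\alpha<2$. We write $\|f\|_q$ for the $L^q$ norm over one horizontal period, $|f|_q$ for the $L_z^q$ norm at fixed $x$, and $X_q=L_x^\infty L_z^q$. The space $H_h^s$ is $H_x^sL_z^2$. We set $\spow as=|a|^s\sign a$, $\langle x\rangle=(1+x^2)^{1/2}$, and $\delta_hf(x)=f(x+h)-f(x)$. With $K(h)=c_\alpha|h|^{-1-\alpha}$,
\[
\La f=-\mathrm{p.v.}\!\int_\R K(h)\,\delta_hf\dd h,\qquad
\Gamma[f]=\int_\R K(h)|\delta_hf|_2^2\dd h,\qquad
[f]_m^2=\int_\R K(h)\|\delta_hf\|_m^2\dd h.
\]
Periodic functions are regarded as functions of $x\in\R$ when convenient. The subscripts $t,x,z$ denote derivatives.

\section{Preliminaries}\label{sec:prelim}
\subsection{Smooth solutions and a priori bounds}
We use one result from the earlier theory. It combines the local and continuation theory of \cite[Theorem~4.11 and Proposition~4.12]{ALT} with the bounds on the continuation criterion in \cite[Proposition~4.4]{LT} for $\alpha<3/2$ and in \cite[Theorem~4.10]{ALT} for $\alpha\geq3/2$.

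\begin{theorem}[\cite{ALT,LT}]\label{thm:smooth}
For $u_0\in C^\infty(\overline\Omega)$ with zero vertical mean, \eqref{eq:main} has a unique global smooth solution. On bounded time intervals, each derivative of the solution is bounded in terms of finitely many derivatives of $u_0$.
\end{theorem}

By compactness and uniqueness, the solution depends continuously on $u_0$ in the $C^\infty$ topology. Since $u$ has zero vertical mean, $|u|_\infty\leq|\omega|_1$ and $|\delta_hu|_\infty\leq|\delta_h\omega|_1$. Let $\mathbb P$ subtract the vertical mean. Then
\begin{equation}\label{eq:mild}
u_t+\La u=-\mathbb P(uu_x+w\omega),\qquad |\mathbb P(uu_x+w\omega)|_p\leq4|\omega|_p|u_x|_p.
\end{equation}
The pressure does not appear in the local energy identity
\begin{equation}\label{eq:energy}
\pa_t|u|_2^2+\pa_x\int_0^1u^3\dd z+\La|u|_2^2+\Gamma[u]=0.
\end{equation}

Given a smooth solution, a \emph{passive scalar} is a smooth solution of the linear equation
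\begin{equation}\label{eq:passive}
\theta_t+u\theta_x+w\theta_z+\La\theta=0.
\end{equation}
The drift is smooth, divergence free and tangent to the boundary. Hence \eqref{eq:passive} is globally solvable for smooth data and obeys the comparison principle. The vorticity is a passive scalar.

\begin{lemma}\label{lem:passive}
Let $\theta$ be a passive scalar, with horizontal period at least one. Then $\|\theta(t)\|_q$ is nonincreasing for $1\leq q\leq\infty$. For $1\leq q<\infty$, in the sense of distributions,
\begin{equation}\label{eq:local}
\pa_t|\theta|_q^q+\pa_x\int_0^1u|\theta|^q\dd z+\La|\theta|_q^q+c_q\Gamma[\spow\theta{q/2}]\leq0,
\end{equation}
where $c_1=0$ and $c_q>0$ for $q>1$. Equality holds for $q=2$, with $c_2=1$. For $1<q<\infty$ and $1<m\leq2$,
\begin{equation}\label{eq:serrin}
\int_0^t\|\theta\|_{X_q}^{\alpha q}\dd s\leq C(1+t)\|\theta(0)\|_q^{\alpha q},\qquad
\int_0^\infty[\theta]_m^2\dd s\leq C\|\theta(0)\|_m^2.
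\end{equation}
The constants do not depend on $u$ or on the period.
\end{lemma}

\begin{proof}
For a smooth convex function $\Phi$, we have the C\'ordoba--C\'ordoba identity \cite{CC}
\[
\Phi'(\theta)\La\theta=\La\Phi(\theta)+\int K(h)\bigl(\delta_h\Phi(\theta)-\Phi'(\theta)\delta_h\theta\bigr)\dd h.
\]
For $\Phi(s)=|s|^q$, the bracket is at least $c_q|\delta_h\spow\theta{q/2}|^2$, by homogeneity. Regularizing $\Phi$ and using Fatou's lemma gives \eqref{eq:local} and the monotonicity of the norms.

Let $f=|\theta|_q^{q/2}$. Then $\Gamma[f]\leq\Gamma[\spow\theta{q/2}]$, so \eqref{eq:local} bounds $f$ in $L_t^\infty L_x^2\cap L_t^2\dot H_x^{\alpha/2}$. The first estimate in \eqref{eq:serrin} follows from
\begin{equation}\label{eq:GN}
\|f\|_{L^\infty}^{2\alpha}\leq C\|f\|_{L^2}^{2\alpha-2}\|f\|_{H^{\alpha/2}}^2,
\end{equation}
which holds on circles and intervals of length at least one. The second follows from $\|\delta_h\theta\|_m\leq C\|\theta\|_m^{1-m/2}\|\delta_h\spow\theta{m/2}\|_2$.
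\end{proof}

\subsection{Solutions with $L^p$ vorticity}
\begin{definition}\label{def:sol}
Let $1<p<\infty$ and $m=\min\{p,2\}$. A \emph{solution in $\W^p$} with data $u_0$ is a function $u$ such that:
\begin{enumerate}
\item[(i)] $u\in C([0,\infty);L^p)\cap L^\infty(0,\infty;\W^p)$, $u(0)=u_0$, and $[\omega]_m\in L^2(0,\infty)$;
\item[(ii)] $\omega,u_x\in L^\infty_{\rm loc}((0,\infty);X_p)$, and $t^{1/(\alpha p)}\|\omega(t)\|_{X_p}\to0$ as $t\to0$;
\item[(iii)] equation \eqref{eq:mild} holds in the sense of distributions for $t>0$.
\end{enumerate}
\end{definition}

Condition (i) records the a priori bounds, and (ii) is a condition of Kato type \cite{Kato}. A solution in $\W^p$ is also a solution in $\W^q$ for $1<q<p$.

\subsection{A finite-difference inequality}
\begin{lemma}\label{lem:diff}
Let $1<q<\infty$. If $f,f_x\in L^q$ and $g\in L^{q'}$ are periodic in $x$, then
\begin{equation}\label{eq:diff}
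\Bigl|\iint f_x\,g\dd x\dd z\Bigr|\leq C\int_\R\iint|\delta_hf|\,|\delta_{2h}g|\dd x\dd z\,\frac{\mathrm dh}{h^2}.
\end{equation}
\end{lemma}

\begin{proof}
A change of variables gives
\[
\int_{|h|>\eps}\delta_{-2h}\delta_hf\,\frac{\mathrm dh}{h|h|}=-2\int_\eps^{2\eps}\bigl(f(x+h)-f(x-h)\bigr)\frac{\mathrm dh}{h^2}.
\]
The right side tends to $-4\log2\,f_x$ in $L^q$ as $\eps\to0$. Pair it with $g$ and move $\delta_{-2h}$ onto $g$.
\end{proof}

\section{Global well-posedness}\label{sec:GWP}
\subsection{Smoothing and compactness}
\begin{lemma}\label{lem:smoothing}
There are constants $\eps_0,\eps_1>0$, depending on $\alpha$ and $p$, with the following properties.
\begin{enumerate}
\item[(a)] Let $u$ be a solution in $\W^p$, $0<s<t$, and $q\in\{p,\infty\}$. If $(t-s)^{\beta/\alpha}\sup_{[s,t]}\|\omega\|_{X_p}\leq\eps_0$, then
\[
\|u_x(t)\|_{L_x^qL_z^p}\leq C(t-s)^{-1/\alpha}\|u(s)\|_{L_x^qL_z^p}.
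\]
\item[(b)] Let $p\geq p_*$, $0<\tau\leq1$, and let $u$ be smooth. Suppose $\omega(t_0)=\theta_1+\theta_2$, where $\theta_1,\theta_2$ are smooth and $\|\theta_1\|_p+\tau^{1/(\alpha p)}\|\theta_2\|_\infty\leq\eps\leq\eps_1$. Then
\[
\|\omega(t)\|_{X_p}+\tau^{1/\alpha}\|u_x(t)\|_{X_p}\leq C\eps\tau^{-1/(\alpha p)}\qquad\text{for all }t\geq t_0+2\tau.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $e^{-t\La}$ is positive, and its derivative has $L^1$ norm at most $Ct^{-1/\alpha}$. Put $M=\|\omega\|_{X_p}$ and $y=\|u_x\|_{L_x^qL_z^p}$. By \eqref{eq:mild},
\[
y(t')\leq C(t'-s)^{-1/\alpha}\|u(s)\|_{L_x^qL_z^p}+C\int_s^{t'}(t'-s')^{-1/\alpha}M(s')y(s')\dd s'.
\]
Multiply by $(t'-s)^{1/\alpha}$, take the supremum over $t'\leq t$, and absorb the last term. This proves (a).

For (b), evolve $\theta_1$ and $\theta_2$ as passive scalars. For $t\geq t_0+\tau$, Lemma~\ref{lem:passive} gives $\|M\|_{L^{\alpha p}(t-\tau,t)}\leq C\eps$. Hence $M(s)\leq M_0:=C\eps\tau^{-1/(\alpha p)}$ for some $s\in[t-\tau,t]$. By \eqref{eq:local} and $|u|_\infty\leq M$,
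\[
M(t')^p\leq M_0^p+C\int_s^{t'}(t'-s')^{-1/\alpha}M(s')^{p+1}\dd s'.
\]
Since $1/p\leq\beta$, we have $\tau^{\beta/\alpha}M_0\leq C\eps$. A continuity argument gives $M(t)\leq2M_0$. The bound on $u_x$ now follows from (a), with $s=t-\tau$.
\end{proof}

Note that $1<2/\alpha<p_*$.

\begin{lemma}\label{lem:compact}
Let $2/\alpha<p<\infty$, and let $u^N$ be smooth solutions with $u^N(0)\to u_0$ in $\W^p$. Assume that $\omega^N$ and $u_x^N$ are bounded in $L^\infty_{\rm loc}((0,\infty);X_p)$, and that
\[
\lim_{t\to0}\,\limsup_{N\to\infty}\,t^{1/(\alpha p)}\|\omega^N(t)\|_{X_p}=0.
\]
Then a subsequence converges in $C([0,T];L^p)$, for every $T$, to a solution in $\W^p$ with data $u_0$.
\end{lemma}

\begin{proof}
On compact subsets of $t>0$, the functions $u^N$ are bounded in $W^{1,p}\cap L^\infty$ and the $w^N$ are bounded. By \eqref{eq:mild} and the Arzel\`a--Ascoli theorem, a subsequence converges in $C_{\rm loc}((0,\infty);L^p)$. We may pass to the limit in $(u^N)^2$ and $u^Nw^N$, so the limit satisfies (iii). The bounds in (i) and (ii) follow by lower semicontinuity.

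It remains to show that $u^N(t_N)\to u_0$ in $L^p$ whenever $t_N\to0$. Let $m=\min\{p,2\}$ and $t\leq1$. The energy is nonincreasing, so \eqref{eq:serrin} gives
\[
\|u^N(t)\|_2^2\leq\frac1t\int_0^t\|u^N\|_m^m\|u^N\|_\infty^{2-m}\dd s\leq Ct^{-\frac{2-m}{\alpha m}}.
\]
By \eqref{eq:energy} and interpolation,
\[
\int_t^{2t}\|u^N\|_{H_h^{1/2}}^2\dd s\leq Ct^{1-\frac1\alpha}\|u^N(t)\|_2^2\leq Ct^{1-\frac2{\alpha m}}.
\]
The last exponent is positive, so these bounds can be summed over dyadic intervals. Tested against a smooth function, the nonlinearity is at most $C\|u^N\|_{H_h^{1/2}}^2$. Therefore $\omega^N(t_N)\rightharpoonup\omega_0$ in $L^p$. Since $\|\omega^N(t_N)\|_p\leq\|\omega^N(0)\|_p\to\|\omega_0\|_p$, the convergence is strong.
\end{proof}

\subsection{The difference estimates}
For two solutions $u,\tu$, put $v=\tu-u$ and $\phi=\int_0^zv$. Then
\begin{equation}\label{eq:v}
v_t+\tu v_x+\widetilde wv_z+\La v=-vu_x+\phi_x\omega-Q_x,\qquad Q=-\int_0^1(u+\tu)v\dd z.
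\end{equation}
For $t>0$, we have $v\in W^{1,p}\cap L^\infty$ and $v_t+\La v\in L^p$, locally uniformly in time. Mollification in $x$ thus justifies the energy estimates below.

\begin{proposition}\label{prop:large}
If $3/2\leq\alpha<2$, solutions in $\W^{p_*}$ are determined by their data.
\end{proposition}

\begin{proof}
Here $p=p_*\in(1,2]$. Set
\[
V=\spow v{p/2},\quad y=\|V\|_2,\quad \overline V=\|V\|_{X_2},\quad M=\|\omega\|_{X_p}+\|\tom\|_{X_p},\quad G=[\omega]_p+[\tom]_p.
\]
When $y>0$, define $R\geq1$ by $y^2R^\alpha=y^2+\|\Lambda_h^{\alpha/2}V\|_2^2$. Then
\[
\overline V\leq CyR^{1/2},\qquad \|\delta_hV\|_2\leq Cy\min\{1,R|h|\}^{\alpha/2}.
\]
Testing \eqref{eq:v} with $\spow v{p-1}$ gives
\[
\frac1p\ddt y^2+cy^2(R^\alpha-1)\leq\iint\bigl(-u_x|v|^p+\phi_x\,\omega\spow v{p-1}-Q_x\spow v{p-1}\bigr).
\]
We apply \eqref{eq:diff} to each term, using the elementary bounds
\begin{gather*}
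|\delta_h\phi|_\infty\leq|\delta_hv|_p\leq C\overline V^{\frac2p-1}|\delta_hV|_2,\qquad
\|\delta_hv\|_p\leq Cy^{\frac2p-1}\|\delta_hV\|_2,\\
|\delta_h\spow v{p-1}|_{p'}\leq C|\delta_hV|_2^{2/p'},\qquad
\bigl|\delta_h|v|^p\bigr|_1\leq2\overline V|\delta_hV|_2\leq C\overline V^{2/p}|\delta_hV|_2^{2/p'},\\
|\delta_hQ|\leq M|\delta_hv|_p+\overline V^{2/p}\bigl(|\delta_h\omega|_p+|\delta_h\tom|_p\bigr).
\end{gather*}
By H\"older's inequality, the right side of the energy inequality is at most
\[
CMy^2\int\min\{1,R|h|\}^{\frac\alpha2+\frac\alpha{p'}}\frac{\mathrm dh}{h^2}
+Cy^2R^{\frac1p}\int\bigl(\|\delta_h\omega\|_p+\|\delta_h\tom\|_p\bigr)\min\{1,R|h|\}^{\frac\alpha{p'}}\frac{\mathrm dh}{h^2}.
\]
We have $\frac\alpha2+\frac\alpha{p'}-1=(2-\alpha)(\alpha-\frac12)>0$ and $\frac1p+1-\frac\alpha2=\frac\alpha2$. With Cauchy--Schwarz in the second integral, the bound becomes $Cy^2(MR+GR^{\alpha/2})$. Young's inequality yields
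\[
\ddt y^2\leq C\bigl(1+M^{\alpha p}+G^2\bigr)y^2.
\]
Since $\alpha/2>1/p$, the Gagliardo--Nirenberg inequality gives
\[
\|\omega\|_{X_p}^{\alpha p}\leq C\|\omega\|_p^{\alpha p-2}\bigl(\|\omega\|_p+[\omega]_p\bigr)^2,
\]
and likewise for $\tom$. So the coefficient is integrable up to $t=0$. As $y$ is continuous and $y(0)=0$, Gr\"onwall's inequality gives $y=0$.
\end{proof}

For smaller $\alpha$ we use the weighted estimate announced in the introduction.

\begin{proposition}\label{prop:ghost}
Let $u$ be a smooth solution and $\tu$ a solution in $\W^2$. Suppose that
\[
t^{\beta/\alpha}\bigl(\|\omega(t)\|_{X_2}+\|\tu(t)\|_\infty\bigr)\leq\eps\qquad\text{for }s\leq t\leq t_0,
\]
where $s>0$ and $\eps$ is small, depending only on $\alpha$. Then
\[
\|v(t)\|_2^2\leq2(t/s)^{C\eps^{\beta/2}}\|v(s)\|_2^2\qquad\text{for }s\leq t\leq t_0.
\]
\end{proposition}

\begin{proof}
Let $\rho=|\omega|_2^2$, $j=\int_0^1u\omega^2\dd z$, $g=|v|_2$, and $W=1+t^{2\beta/\alpha}\rho\in[1,2]$. It suffices to show that
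\[
\ddt\int Wg^2\dd x\leq C\eps^{\beta/2}t^{-1}\int g^2\dd x.
\]
By \eqref{eq:scaling}, we may work at $t=1$; no constant below depends on the period. Set $E=\int g^2$, $D=\int\Gamma[v]$, and $D'=\int g^2\Gamma[\omega]$. By \eqref{eq:local} with $q=2$ and by \eqref{eq:v},
\begin{align*}
\ddt\int Wg^2+D+D'&\leq\frac{2\beta}\alpha\int\rho g^2-2\int\rho\La g^2\\
&\quad+\int j\,(g^2)_x+\iint\bigl(\rho_x\tu v^2-2u_xWv^2+2\phi_xW\omega v\bigr).
\end{align*}
The pressure term has vanished because $W$ does not depend on $z$. Put $A_h=|\delta_hv|_2$ and $B_h=g|\delta_h\omega|_2$. Since $|v|\leq\eps$ and $\tu=u+v$,
\begin{gather*}
|\delta_hu|_\infty\leq|\delta_h\omega|_2\leq2\eps,\qquad |\delta_h\rho|+|\delta_hj|\leq C\eps|\delta_h\omega|_2,\qquad |\delta_h\phi|_\infty\leq A_h,\\
|\delta_h(v^2)|_1+|\delta_h(\tu v^2)|_1+|\delta_h(Wv^2)|_1\leq C\bigl(gB_h+gA_h+A_h^2\bigr),\\
|\delta_h(W\omega v)|_1\leq C(B_h+\eps A_h).
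\end{gather*}
The first two terms on the right are at most $C\eps(E+D+D')$. By \eqref{eq:diff}, the others are at most $C(ab+b^2+\eps a^2)$, where
\[
a^2=\iint A_h^2\dd x\,\frac{\mathrm dh}{h^2}\leq C(E+D),\qquad
b^2=\iint B_h^2\dd x\,\frac{\mathrm dh}{h^2}\leq C\eps^\beta(D'+E).
\]
For the last bound, use $h^{-2}\leq C\eps^\beta K(h)$ when $|h|\leq\eps$, and $B_h\leq2\eps g$ otherwise. The right side is therefore at most $C\eps^{\beta/2}(E+D+D')$. Absorbing $D+D'$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:GWP}}
Let $u^N$ be any smooth solutions with $u^N(0)\to u_0$ in $\W^p$. Given $0<\eps\leq\eps_1$, choose a smooth $\theta_2$ with $\|\omega_0-\theta_2\|_p<\eps/2$. For all large $N$ and all small $\tau$, independently of each other, Lemma~\ref{lem:smoothing}(b) applies at $t_0=0$. Thus the hypotheses of Lemma~\ref{lem:compact} hold, and a subsequence converges to a solution $u$ with $\|\omega(t)\|_p\leq\|\omega_0\|_p$.

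For uniqueness we may take $p=p_*$. By Proposition~\ref{prop:large}, we may also assume $\alpha<3/2$, so that $p>2$. Let $\tu$ be any solution with data $u_0$. By Definition~\ref{def:sol}(ii) and Lemma~\ref{lem:smoothing}(a) with $s=t/2$, both $\|u_x(t)\|_p$ and $\|\tu_x(t)\|_p$ are at most $Ct^{-1/\alpha}$ for small $t$. Duhamel's formula for \eqref{eq:mild} gives $\|v(t)\|_1\leq Ct^{\beta/\alpha}$. Interpolating with the bound in $L^p$, we obtain
\[
\|v(t)\|_2^2\leq Ct^\vartheta\qquad\text{for some }\vartheta=\vartheta(\alpha)>0.
\]
Choose $\eps$ so that the exponent in Proposition~\ref{prop:ghost} is at most $\vartheta/2$. There is $t_0>0$ such that this proposition applies to $u^N$ and $\tu$ for all large $N$ and all $0<s<t_0$. Letting $N\to\infty$ gives
\[
\|v(t)\|_2^2\leq C(t/s)^{\vartheta/2}s^\vartheta.
\]
Letting $s\to0$ shows that $v=0$ on $[0,t_0]$. The argument can be restarted at any time at which the two solutions agree, so they agree for all times.

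By uniqueness, the whole sequence $u^N$ converges to $u$ in $C([0,T];L^p)$. As the smooth approximating data were arbitrary, a diagonal argument gives the continuity of the solution map. \qed

\section{Instability of modulated shear flows}\label{sec:linear}
Integrating \eqref{eq:main} in $z$ gives the equation for the stream function,
\begin{equation}\label{eq:psi}
\psi_t+\La\psi+\cN(\psi,\psi)=0,\qquad
\cN(\psi,\phi)=\pa_x\cI(\psi_z\phi_z)-\tfrac12(\psi_z\phi_x+\psi_x\phi_z),
\end{equation}
where $\cI g=\int_0^zg-z\int_0^1g$. For a shear $V(z)$, put $\cA_V\phi=2\cI(V\phi_z)-V\phi$. The linearization of \eqref{eq:psi} at $V$ is $\phi_t+\cA_V\phi_x+\La\phi=0$.

\subsection{A cycle of shear profiles}
Fix a large integer $M$. Let $\varrho_0=0$, and choose $\varrho_1,\dots,\varrho_{M-1}\in C_c^\infty(0,1)$ as follows. Each equals $1$ on $[1/M,1-1/M]$ and is monotone on both sides of this interval. Moreover, $\varrho_{i+1}=1$ near $\supp\varrho_i$ for $i\leq M-2$. Extend the index periodically modulo $M$. For $n\in\Z$, define
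\[
U_n(z)=\varrho_{n+j}(2Mz-j)\quad\text{on }\Bigl[\frac j{2M},\frac{j+1}{2M}\Bigr],\ 0\leq j<M,\qquad U_n(1-z)=-U_n(z),
\]
and let $\Psi_n=\int_0^zU_n$. These smooth profiles have zero mean and are periodic in $n$. They all have the same distribution of values, and $|U_n|=1$ outside a set of measure at most $3/M$.

By construction, $\supp U_n'$ is disjoint from $\supp U_{n-1}$. Also, the sets $\{U_n'>0\}$ and $\{U_n'<0\}$ have disjoint closures. Take cutoffs $\zeta_\pm$ equal to one on these two sets, with disjoint supports in $(0,1)\setminus\supp U_{n-1}$. The function $\Theta_n=(\zeta_++\zeta_-)\Psi_n-\zeta_++\zeta_-$ belongs to $C_c^\infty(0,1)$ and satisfies
\begin{equation}\label{eq:Theta}
\supp\Theta_n\cap\supp U_{n-1}=\emptyset,\qquad |\Theta_n-\Psi_n|\leq1,\qquad (\Theta_n-\Psi_n)U_n'=-|U_n'|.
\end{equation}
We choose $\Theta_n$ periodic in $n$.

\subsection{The spectrum}
Fix $n$ and write $U=U_n$. Let $Y$ be the dual of $H^1(0,1)$. If $\phi$ vanishes at $z=0,1$, then $\cA_U\phi=\cA\phi$, where
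\[
\cA\phi=U\phi-2\cI(U'\phi).
\]
Since $\cI$ maps $Y$ to $L^2$, the operator $\cA$ is bounded on $Y$ and differs from multiplication by $U$ by a compact operator. Its non-real spectrum thus consists of isolated eigenvalues of finite multiplicity, and is symmetric under conjugation. The corresponding generalized eigenfunctions are smooth and vanish at $z=0,1$, as one sees by dividing by $U-c$. As in \cite{Ren}, the eigenvalues are governed by
\[
D(c)=\int_0^1(U-c)^{-2}\dd z,
\]
which does not depend on $n$.

\begin{lemma}\label{lem:spec}
If $M$ is large, there are $\mu>1/2$, an eigenfunction $\phi_c$ of $\cA$ with eigenvalue $c=i\mu$, and a bounded functional $\fm$ on $Y$ such that
\begin{equation}\label{eq:spec}
\Bigl\|e^{-i\tau\cA}-e^{\mu\tau}\frac{\phi_c\,\fm(\cdot)}{D'(c)}\Bigr\|_{Y\to Y}\leq Ce^{\tau/2},\qquad\tau\geq0.
\end{equation}
Moreover, $\cA\Theta_{n+1}=0$, and for every bounded $V$,
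\begin{equation}\label{eq:probe}
\fm(\cA_V\Theta_{n+1})=-\frac2{\mu^2}\int_0^1V\Theta_{n+1}'\dd z.
\end{equation}
\end{lemma}

\begin{proof}
For non-real $c$, the equation $\cA\phi=c\phi$ says that $\phi(0)=\phi(1)=0$ and that $(U-c)\phi'-U'\phi$ is constant. Hence $c$ is an eigenvalue exactly when $D(c)=0$, and the eigenspace is spanned by $\phi_c=(U-c)\int_0^z(U-c)^{-2}$.

There are no zeros with $|c|\geq3$, since there $\re(1-U/c)^{-2}>0$. As $M\to\infty$, we have $D(c)\to(1+c^2)/(1-c^2)^2$ uniformly on $\im c\geq1/2$. By Rouch\'e's theorem, $D$ has exactly one zero in this half-plane, and it is simple and close to $i$. It is purely imaginary because $D(-\bar c)=\overline{D(c)}$.

For this zero, let $\fm(\phi)=2\int_0^1\phi\,U'(U-c)^{-3}\dd z$. If $\phi\in H_0^1$, then $\fm(\phi)=\int_0^1\phi'(U-c)^{-2}\dd z$. Integration by parts and $D(c)=0$ give $\fm(\cA\phi)=c\,\fm(\phi)$ and $\fm(\phi_c)=D'(c)\neq0$. So $c$ is algebraically simple, with spectral projection $\phi_c\fm/D'(c)$. The rest of the spectrum is a compact subset of $\{\im c<1/2\}$, which proves \eqref{eq:spec}.

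Finally, $U$ vanishes on $\supp\Theta_{n+1}$. This gives $\cA\Theta_{n+1}=0$ and $\fm(V\Theta_{n+1})=0$. It also gives $\fm(\cI g)=\int g(U-c)^{-2}=c^{-2}\int g$ for $g=V\Theta_{n+1}'$, which is \eqref{eq:probe}.
\end{proof}

We fix such an $M$. By conjugation, $\|e^{-i\tau\cA}\|\leq Ce^{\mu|\tau|}$ for all real $\tau$. Let $k>0$ maximize the growth rate $\mu\xi-\xi^\alpha$ over $\xi>0$, and set
\[
\gamma=\mu k-k^\alpha>0.
\]

\subsection{Growth and control for a long piece of shear flow}
Let $L$ be large, and set
\[
T=C_1\log L,\qquad I_j=[(10-j)L,(11+j)L]\quad(0\leq j\leq9).
\]
The constant $C_1$ will be fixed in Section~\ref{sec:cascade}. A \emph{cutoff} is a function $g(x/L)$, with $g$ fixed, smooth and valued in $[0,1]$. Let $\chi$ be a cutoff equal to $1$ on $I_0$ and supported in $I_1$. We consider bounded $Y$-valued solutions of
\begin{equation}\label{eq:lin}
a_t-\cL a=f\quad\text{on }\R\times[0,T],\qquad \cL=-\chi(x)\cA\pa_x-\La.
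\end{equation}
They are determined by $a(0)$ and $f$, by Duhamel's formula for $e^{-t\La}$. We use the norms
\[
\|a\|_*=\sup_x\|a(x)\|_Y,\qquad
\tn f_t=\sup_y\int_{(t-1)_+}^t\sup_{|x-y|\leq1}\|f(x,s)\|_Y\dd s,\qquad \tn f=\sup_{t\leq T}\tn f_t.
\]

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item[(a)] Let $\kappa>\gamma$ and let $L$ be large. If $a(0)=0$, then
\[
\|a(t)\|_*\leq C_\kappa\sup_{s\leq t}e^{\kappa(t-s)}\tn f_s.
\]
\item[(b)] Fix $\eps'>0$ and $C_1$. There are a finite-dimensional space $E$ of smooth real functions vanishing at $z=0,1$, and constants $B_i$, such that the following holds for large $L$. There is a linear map $\cB$ from real forcings to $C_c^\infty(I_2;E)$ with
\[
\|\pa_x^i\cB f\|_*\leq B_iL^{\eps'}\tn f\qquad(i\geq0),
\]
such that the solution with $a(0)=\cB f$ satisfies $\|a(t)\|_*\leq L^{\eps'}\tn f$ on $[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
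We use Levi's parametrix method, combined in (b) with the Lyapunov--Perron formula. For $0\leq\rho\leq1$, let $G_\rho(t,x)$ be the kernel with symbol
\[
g_\rho(t,\xi)=e^{-t|\xi|^\alpha}e^{-it\rho\xi\cA}.
\]
Put $\Xi(t,x)=\langle x\rangle^{-2}+\tau^{-1}\langle x/\tau\rangle^{-2}$, where $\tau=\min\{1,|t|^{1/\alpha}\}$. Since $|\xi|^{\alpha-2}$ is locally integrable, both $g_\rho$ and $\pa_\xi(\xi g_\rho)$ belong to $W^{2,1}(\R_\xi)$. For $t\geq1$, their norms are at most $Ct^Ce^{\gamma t}$. For $t\leq1$, their norms are bounded after the substitution $\xi\to t^{-1/\alpha}\xi$. Hence, for every $\kappa'>\gamma$,
\begin{equation}\label{eq:kernel}
\|G_\rho(t,x)\|+|x|\,\|\pa_xG_\rho(t,x)\|\leq Ce^{\kappa't}\,\Xi(t,x),\qquad t>0.
\end{equation}
Note that $\sum_{j\in\Z}\sup_t\int_j^{j+1}\Xi(t,x)\dd x<\infty$. So convolution with $\Xi$ over a unit time interval is controlled by $\tn{\cdot}_s$.

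Define
\[
\mathcal Pf(x,t)=\int_0^t\!\!\int G_{\chi(y)}(t-s,x-y)f(y,s)\dd y\dd s.
\]
Then $(\pa_t-\cL)\mathcal Pf=f+\mathcal Qf$, where $\mathcal Q$ has kernel $(\chi(x)-\chi(y))\cA\pa_xG_{\chi(y)}$. By \eqref{eq:kernel}, this kernel is at most $CL^{-1}e^{\kappa'(t-s)}\Xi$. Take $\gamma<\kappa'<\kappa$. In the norm $\sup_{s\leq t}e^{-\kappa s}\tn f_s$, the operator $\mathcal Q$ has size $O(1/L)$. Thus $a=\mathcal P(1+\mathcal Q)^{-1}f$, and (a) follows.

For (b), let $\eta=\min\{\eps',1/2\}/(10C_1)$. Choose $\eta'>0$ so that $2\eta'|\xi|-|\xi|^\alpha\leq\eta$ for all $\xi$. Let $c_i$ be the finitely many eigenvalues of $\cA$ with $|\im c_i|>\eta'$, and let $\Pi_i$ be their spectral projections. Let $E$ consist of the real elements in the sum of their ranges. Take a smooth function $\vartheta$ equal to $0$ on $(-\infty,\eta]$ and to $1$ on $[2\eta,\infty)$, and put
\[
\Pi_\rho(\xi)=\sum_i\vartheta\bigl(\rho\xi\im c_i-|\xi|^\alpha\bigr)\Pi_i.
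\]
This symbol is smooth and supported in a fixed compact set away from $\xi=0$, and $\Pi_0=0$. Let $G_\rho^u$ and $G_\rho^s$ be the kernels with symbols $g_\rho\Pi_\rho$ and $g_\rho(1-\Pi_\rho)$. Both are real.

For $t\leq1$, the kernel $G_\rho^u$ takes values in the operators from $Y$ to $E$, and is a Schwartz function of $x$ whose seminorms grow at most polynomially in $|t|$. On the kernel of $\sum\Pi_i$ we have $\|e^{-i\tau\cA}\|\leq Ce^{2\eta'|\tau|}$. Therefore the proof of \eqref{eq:kernel} applies to $G_\rho^s$ with $\kappa'=3\eta$.

Now define $\mathcal P$ by integrating over $0\leq s\leq T$, with the kernel $G_\rho^s\mathbf 1_{t>0}-G_\rho^u\mathbf 1_{t<0}$ in place of $G_\rho$. This kernel has the same jump at $t=0$. Since $Te^{3\eta T}=o(L^{\min\{\eps',1/2\}/2})$, the new operator $\mathcal Q$ is small in the norm $\tn\cdot$. So $a^1=\mathcal P(1+\mathcal Q)^{-1}f$ solves \eqref{eq:lin}, with $\|a^1(t)\|_*\leq L^{\eps'/2}\tn f$.

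Only $G^u$ contributes to $a^1(0)$, and only points $y\in I_1$. Let $\cB f$ be the product of $a^1(0)$ with a cutoff that equals $1$ near $I_1$ and is supported in the interior of $I_2$. It has the stated bounds. The discarded part $a^2$ is $O(L^{-j})\tn f$ with all its derivatives, for every $j$. Apply (a) with $\kappa=2\gamma$ and forcing $\cL a^2$. The evolution of $a^2$ is then $O(L^{2\gamma C_1-j})\tn f$ on $[0,T]$, which is negligible.
\end{proof}

\section{The cascade}\label{sec:cascade}
\subsection{The initial data and rough bounds}
Set
\[
\lambda=(\log L)^{1/\alpha},\quad \ell_n=L^{-1}\lambda^{-n},\quad \sigma=L^{-\alpha/2},\quad \eps=\frac{2-\alpha}{100},\quad C_0=\frac3\gamma,\quad T_0=C_0\log L.
\]
We take $C_1>C_0$. Let $\chi_1$ be a cutoff supported in $I_0$ and equal to $1$ on its middle half. Let $Z$ be a cutoff equal to $1$ on $I_3$ and supported in $I_4$. Let $Z_1$ be a cutoff equal to $1$ on $I_5$ and supported in $I_6$.

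A \emph{control} is a smooth function $b_n(x,z)$, supported in $x\in I_2$ and vanishing at $z=0,1$, with $\|b_n\|_{C^2}\leq\sigma$. Given $N$ and controls $b_1,\dots,b_N$, put
\begin{equation}\label{eq:data}
\psi_{0,n}=\chi\Psi_n+\sigma\chi_1\cos(kx)\,\Theta_{n+1}+b_n,\qquad
u_0(x,z)=\sum_{n=1}^N\ell_n^{-\beta}(\pa_z\psi_{0,n})(x/\ell_n,z),
\end{equation}
extended with period one. The $n$th summand is supported in $8\lambda^{-n}\leq x\leq13\lambda^{-n}$.

Let $u$ be the smooth solution with these data. We split $\omega=\sum_n\omega^n$, where $\omega^n$ is the passive scalar issued from the $n$th summand, and $\omega^n=0$ for $n>N$. Partial sums are denoted by $\omega^{\leq n}$, $\omega^{>n}$, and so on.

To work \emph{at level $n$} means to rescale $u$ and all the $\omega^j$ by \eqref{eq:scaling} with $\ell=\ell_n$, keeping their names. The period becomes $L\lambda^n$. One unit of time at level $n$ equals $\lambda^\alpha=\log L$ units at level $n+1$.

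Until Section~\ref{subsec:end}, constants are independent of $n$, $N$, $L$, $C_1$ and the controls, unless stated otherwise. We always take $L$ large depending on $C_1$. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $n$, $N$, the controls, and the indicated times.

\begin{lemma}\label{lem:rough}
At any level $n\geq1$, let $X(t)=\int_0^t\|u\|_\infty$ and $H(t)=\sup_{x\in I_8}|u|_\infty$. For all $t\geq0$ and $j\geq0$,
\begin{gather}
\|\omega^{\leq n}\|_\infty\leq C,\qquad\|\omega^{<n}\|_\infty\leq C\lambda^{-\beta},\qquad\|\omega^{n+j}\|_1\leq CL\lambda^{-j(1-\beta)},\label{eq:R1}\\
X(t)\leq C(1+t)L^{\alpha/2}.\label{eq:R2}
\end{gather}
For $0\leq s\leq t\leq T$,
\begin{equation}\label{eq:R3}
\int_s^tH^2\leq C(1+t-s),\qquad \int_{|x|\leq\lambda L/4}(1-Z_1)|\omega^{\leq n}(t)|_1\dd x\leq CTL^{\alpha/2}.
\end{equation}
For $t\leq T\log L$,
\begin{equation}\label{eq:R4}
\int_0^{L\lambda^n}(1-Z)|\omega^n(t)|_1\dd x=o(L).
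\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{eq:R1} hold initially and are propagated by Lemma~\ref{lem:passive}. Take $q=2/\alpha<p_*$. Then $\|\omega^{>n}\|_q\leq CL^{1/q}$, so \eqref{eq:serrin} gives $\int_0^t\|\omega^{>n}\|_{X_q}^2\leq C(1+t)L^\alpha$. Since $\|u\|_\infty\leq C+\|\omega^{>n}\|_{X_q}$, we obtain \eqref{eq:R2}.

In particular, $X(T)\leq L/4$. For $j\in\{6,8\}$, take a smooth nonincreasing function $g_j$ equal to $1$ on $[0,j+\frac34]$ and to $0$ on $[j+\frac32,\infty)$. For $t\leq T$, set
\begin{equation}\label{eq:moving}
\zeta_j(x,t)=g_j\Bigl(\frac{|x-21L/2|+X(t)}L\Bigr).
\end{equation}
Then $\zeta_j=1$ on $I_j$, it is supported in $I_{j+1}$, and $(\pa_t+u\pa_x)\zeta_j\leq0$.

Test \eqref{eq:local} for $\omega^{>n}$ with $\zeta_8$. The function $f=|\omega^{>n}|_q^{q/2}$ vanishes initially on $I_9$, and $|\La\zeta_8|\leq CL^{-\alpha}\langle x/L\rangle^{-1-\alpha}$. Therefore
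\[
\sup_{t\leq T}\int_{I_8}f^2+\int_0^T\!\!\int_{I_8}\Gamma[f]\leq CTL^{1-\alpha}.
\]
Since $f^{2\alpha}=|\omega^{>n}|_q^2$, inequality \eqref{eq:GN} on $I_8$ gives $\int_0^T\sup_{I_8}|\omega^{>n}|_q^2=o(1)$. This proves the bound on $H$.

For a smooth function $g(x)\geq0$, \eqref{eq:local} with $q=1$ gives
\[
\ddt\int g|\theta|_1\dd x\leq\int\bigl(\|u\|_\infty|g'|+|\La g|\bigr)|\theta|_1\dd x.
\]
For \eqref{eq:R4}, take $\theta=\omega^n$ and let $g$ be the periodic extension of $1-Z$. The right side is at most $C(1+\|u\|_\infty)$, and \eqref{eq:R2} applies. For the second bound in \eqref{eq:R3}, take $\theta=\omega^{\leq n}$, and let $g$ be $1-Z_1$ times a smooth truncation to $|x|<\lambda L/2$. Then $\|g'\|_{L^1}+\|\La g\|_{L^1}\leq C$, so the same bound holds. In both cases $g\theta$ vanishes initially.
\end{proof}

We will often use the following consequence of \eqref{eq:R1}:
\begin{equation}\label{eq:R5}
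\int_\R\langle x/L\rangle^{-1-\alpha}|\omega|_1\dd x\leq CL.
\end{equation}

\subsection{A signed trace of the dissipation}
Let $\bar\chi=L^{-1}\int\chi$. At level $n$, define
\[
\bar\omega^n(z,t)=\frac1L\int_0^{L\lambda^n}\omega^n\dd x,\qquad
s_n(t)=\int_0^1\bigl(\bar\omega^n-\bar\chi U_n'\bigr)\Theta_n\dd z.
\]
This is the quantity that level $n-1$ will detect.

\begin{lemma}\label{lem:signal}
We have $|s_n(t)|\leq C$ for all $t$. If $n>N$, then $s_n\geq\bar\chi\int_0^1U_n^2$. If $n\leq N$ and $t\leq T$, then
\begin{align}
s_n(t)&=-\frac1L\iint Z(u-\chi U_n)\Theta_n'+o(1),\label{eq:S1}\\
s_n(t)&\geq\frac1{4L}\int_0^t\!\!\int_{I_0}\Gamma[u]\dd x\dd s-o(1).\label{eq:S2}
\end{align}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:R1}. We drop the index $n$ from $U,\Psi,\Theta$. By \eqref{eq:Theta},
\begin{equation}\label{eq:S3}
s_n\geq\int_0^1(\bar\omega^n-\bar\chi U')\Psi\dd z+\bar\chi|U'|_1-|\bar\omega^n|_1.
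\end{equation}
With $\bar\omega^n=0$, this gives the claim for $n>N$.

Let $n\leq N$. By \eqref{eq:R1} and \eqref{eq:R4}, $\bar\omega^n=L^{-1}\int Z\omega\dd x+o(1)$ in $L_z^1$. Integration by parts in $z$ proves \eqref{eq:S1}. Since $\|\omega^n\|_1$ is nonincreasing, $|\bar\omega^n|_1\leq\bar\chi|U'|_1+o(1)$. So \eqref{eq:S3} gives
\begin{equation}\label{eq:S4}
s_n\geq-\frac1L\iint Z(u-\chi U)U-o(1).
\end{equation}

Fix $0<\eta\leq1$ and test \eqref{eq:energy} with $g=Z/(\chi+\eta)$. By \eqref{eq:R3} and \eqref{eq:R5}, the flux term contributes at most $C_\eta\int_0^TH^2\leq C_\eta T$. By \eqref{eq:R2} and \eqref{eq:R5}, the term with $\La g$ contributes at most $C_\eta L^{1-\alpha}X(T)=o(L)$. As $g\chi^2\leq\chi$, we obtain
\[
\iint gu^2+\int_0^t\!\!\int g\,\Gamma[u]\leq\iint\chi U^2+o(L).
\]
Moreover, $2ZuU\leq gu^2+Z(\chi+\eta)U^2$, and $g\geq1/2$ on $I_0$. Therefore
\[
2\iint Z(u-\chi U)U\leq-\frac12\int_0^t\!\!\int_{I_0}\Gamma[u]+C\eta L+o(L).
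\]
Insert this in \eqref{eq:S4}. Since $\eta$ is arbitrary, \eqref{eq:S2} follows.
\end{proof}

\subsection{The perturbation equation}
We work at a level $n\leq N$, on $[0,T]$, and write $U=U_n$, $\Psi=\Psi_n$, and $\Theta=\Theta_{n+1}$. Define the decaying wave and the approximate solution by
\[
\psi^{w}=\sigma\chi_1e^{-k^\alpha t}\cos(kx)\,\Theta,\qquad
\psi^{a}=\chi\Psi+\psi^{w}-t\,\cN(\chi\Psi,\chi\Psi).
\]
They are supported in $x\in I_1$ and vanish at $z=0,1$. The term $\cN(\chi\Psi,\chi\Psi)$ is $O(1/L)$, and its $x$-derivative is $O(1/L^2)$. We will use
\begin{gather}
2\cN(\chi\Psi,\phi)=\chi\cA\phi_x+\chi'\bigl(2\cI(U\phi_z)-\Psi\phi_z\bigr),\label{eq:Nlin}\\
\La(e^{ikx}g)-k^\alpha e^{ikx}g=O\bigl(\|g_x\|_\infty+\|g_{xx}\|_\infty\bigr).\label{eq:WKB}
\end{gather}
The second formula follows from the integral representation of $\La$, since $\alpha>1$. Recall that $\cA\Theta=0$. Hence the residual $\cR=\psi^a_t+\La\psi^a+\cN(\psi^a,\psi^a)$ satisfies
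\begin{equation}\label{eq:res}
|\cR|+|\cR_z|\leq C\bigl(L^{-\alpha}+\sigma^2+\sigma TL^{-1}+T^2L^{-2}\bigr)\leq CL^{-\alpha}.
\end{equation}

Put $\phi=\psi-\psi^a$ and $r=\phi_z$. Then $\phi(0)=b_n$ on $I_9$. The solution is rough near $x=0$, so we estimate only a localized energy norm and a localized weak norm. Let $Q_y=(y-1,y+1)\times(0,1)$ and $\|f\|_\ul=\sup_y\|f\|_{L^2(Q_y)}$. With $\zeta=\zeta_6$ from \eqref{eq:moving}, define
\[
\cE(t)^2=\sup_{(t-1)_+\leq s\leq t}\|\zeta^2r(s)\|_\ul^2+\sup_y\int_{(t-1)_+}^t\|\zeta^2r\|_{H_h^{\alpha/2}(Q_y)}^2\dd s,
\]
and
\[
a=\cJ(Z\phi),\qquad\cJ=(1-\pa_x^2)^{-2}.
\]
The kernel of $\cJ$ and its first two derivatives are bounded by $Ce^{-|x|/2}$.

Let $\varphi$ vanish at $z=0,1$, and let $G$ be supported in $|x-y|\leq2$. Integration by parts gives
\begin{equation}\label{eq:weak}
\Bigl|\iint\varphi_zG\Bigr|\leq C\|\cJ\varphi\|_*\|G\|_{H^6}.
\end{equation}
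Reflect $G$ evenly across $z=0,1$ and mollify it at scale $\varsigma\in(0,1]$. If $G$ is supported in $|x-y|\leq1$, the integral in \eqref{eq:weak} is then at most
\[
C\|G\|_{H^1}\bigl(\varsigma\|\varphi_z\|_\ul+\varsigma^{-5}\|\cJ\varphi\|_*\bigr).
\]
Now let $g$ be smooth and $\|e\|_{H^1(0,1)}\leq1$. The pairing of $\cJ\cN(g,\varphi)(x)$ with $e$ can be written as $\iint\varphi_zG$, where $\|G\|_{H^1(Q_y)}\leq C\|g\|_{C^3}e^{-|x-y|/2}$. A partition of unity yields
\begin{equation}\label{eq:interp}
\|\cJ\cN(g,\varphi)\|_*\leq C\|g\|_{C^3}\bigl(\varsigma\|\varphi_z\|_\ul+\varsigma^{-5}\|\cJ\varphi\|_*\bigr).
\end{equation}
For $\varsigma=1$, the right side is at most $C\|g\|_{C^3}\|\varphi_z\|_\ul$.

\begin{lemma}\label{lem:eqa}
The function $a$ solves \eqref{eq:lin}, with $a(0)=\cJ b_n$ and
\begin{equation}\label{eq:f}
f=\cJ\bigl(F-Z\cR-2\cN(\psi^w,\phi)\bigr)+f',\qquad \tn{f'}_t\leq C\bigl(TL^{-1}\cE(t)+\cE(t)^2\bigr).
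\end{equation}
Here the far field
\[
F(x,z,t)=Z(x)\int K(x-y)\bigl(1-Z_1(y)\bigr)\psi(y,z,t)\dd y
\]
satisfies $|\pa_x^iF|+|\pa_x^iF_z|\leq C_iL^{-\alpha-i}$ for $i\geq0$.
\end{lemma}

\begin{proof}
From \eqref{eq:psi},
\[
(\pa_t+\La)(Z\phi)=[\La,Z]\phi-Z\cR-2\cN(\psi^a,\phi)-Z\cN(\phi,\phi).
\]
The part $[\La,Z]((1-Z_1)\phi)$ of the commutator equals $F$. The supports of $Z$ and $1-Z_1$ are at distance at least $L$, so \eqref{eq:R5} gives the bounds on $F$.

The operator $\cJ[\La,Z]$ has a kernel bounded by $CL^{-1}\langle x-y\rangle^{-\alpha}$. Hence $\|\cJ[\La,Z](Z_1\phi)\|_*\leq CL^{-1}\cE$. By \eqref{eq:Nlin} and the commutator of $\cJ\pa_x$ with $\chi$,
\[
\|2\cJ\cN(\chi\Psi,\phi)-\chi\cA a_x\|_*\leq CL^{-1}\cE.
\]
By \eqref{eq:interp}, the last summand of $\psi^a$ contributes at most $CTL^{-1}\cE$.

For the quadratic term, we use the following inequality, valid for $G$ Lipschitz in $x$ and supported in $|x-y|\leq3/4$:
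\begin{equation}\label{eq:half}
\Bigl|\iint G\phi_xr\Bigr|\leq C\bigl(\|G\|_\infty+\|G_x\|_\infty\bigr)\|\phi\|_{H_h^{1/2}(Q_y)}\|r\|_{H_h^{1/2}(Q_y)}.
\end{equation}
Since $H^1(0,1)\subset L^\infty$, it gives
\[
\|\cJ(Z\cN(\phi,\phi))(x)\|_Y\leq C\sum_{j\in\Z}e^{-|x-j|/2}\|\zeta^2r\|_{H_h^{1/2}(Q_j)}^2.
\]
Integration in time proves \eqref{eq:f}.
\end{proof}

The next lemma shows that the energy can grow exponentially only if the weak norm does.

\begin{lemma}\label{lem:energy}
For every $\eta>0$, all large $L$, and $t\leq T$,
\[
\cE(t)\leq C_\eta\sup_{s\leq t}e^{\eta(t-s)}\bigl(\|a(s)\|_*+\|\pa_zb_n\|_\infty+L^{-\alpha}\bigr).
\]
\end{lemma}

\begin{proof}
With $u^a=\psi^a_z$ and some function $Q(x,t)$,
\[
r_t+ur_x+wr_z+\La r+Q_x=-ru^a_x+\phi_xu^a_z-\cR_z.
\]
Fix $y\in\R$ and $R\geq1$. Let $m=\langle(x-y)/R\rangle^{-1}$ and $\varphi=\zeta^2m$. Put $E=\iint\varphi^2r^2$ and $D=\iint|\Lambda_h^{\alpha/2}(\varphi r)|^2$. We test the equation with $\varphi^2r$; the term $Q_x$ drops out.

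Since $(\pa_t+u\pa_x)\zeta\leq0$, the transport terms contribute at most $HE/R$. The terms $ru^a_x$ and $\cR_z$ contribute at most $o(1)E+CL^{-\alpha}\sqrt{RE}$.

For the dissipation, a prime denotes evaluation at $x+h$. We have
\[
\iint\varphi^2r\La r=D-\frac12\iiint K(h)(\varphi-\varphi')^2rr'\dd h\dd x\dd z.
\]
If $\zeta\geq\zeta'$, write $\varphi-\varphi'=(\zeta^2-\zeta'^2)m+\zeta'^2(m-m')$, and argue symmetrically otherwise. Since $(m-m')^2\leq mm'\min\{|h/R|,|h/R|^2\}$, we obtain
\[
(\varphi-\varphi')^2\leq2\varphi\varphi'\min\{|h/R|,|h/R|^2\}+C\min\{1,|h|/L\}^2(\varphi m+\varphi'm').
\]
The first part contributes at most $CR^{-\alpha}E$. For $x\in I_7$, we split the following integral at $|h|=L$ and use \eqref{eq:R5}:
\[
\int K(h)\min\{1,|h|/L\}^2|r'|_2\dd h\leq CL^{-\alpha}(1+H).
\]
So the second part contributes at most $CL^{-\alpha}(1+H)\sqrt{RE}$.

It remains to bound $\iint\varphi^2u^a_z\phi_xr$, whose integrand is supported in $I_1$. The map $r\mapsto\int_0^zr$ is compact from $H_h^{\alpha/2}(Q_j)$ to $H_h^{1/2}(Q_j)$. By Ehrling's lemma and \eqref{eq:weak}, for every $\eta'>0$ and every $Q_j$ meeting $I_1$,
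\[
\|\phi\|_{H_h^{1/2}(Q_j)}\leq\eta'\|r\|_{H_h^{\alpha/2}(Q_j)}+C_{\eta'}\|a\|_*.
\]
Also $\sum_jm(j)^2\|\zeta^2r\|_{H_h^{\alpha/2}(Q_j)}^2\leq C(E+D)$, uniformly in $R$. Using \eqref{eq:half} and a partition of unity, we bound the integral by $C\eta'(E+D)+C_{\eta'}R\|a\|_*^2$.

Choose $\eta'$ small and $R$ large, depending on $\eta$. Altogether,
\[
\ddt E+D\leq\Bigl(\eta+\frac{2H}R\Bigr)E+C_\eta\bigl(\|a\|_*^2+L^{-2\alpha}(1+H^2)\bigr),\qquad E(0)\leq CR\|\pa_zb_n\|_\infty^2.
\]
By \eqref{eq:R3}, we may assume that $\frac2R\int_s^tH\leq\frac\eta2(1+t-s)$. Gr\"onwall's inequality and a supremum over $y$ finish the proof.
\end{proof}

\subsection{The laminar solution}
\begin{proposition}\label{prop:quiet}
Fix $C_1$ and let $L$ be large. For every $N$, there are controls $b_1,\dots,b_N$ such that, at every level $n\leq N$,
\begin{equation}\label{eq:quiet}
\|\pa_zb_n\|_\infty+\|a(t)\|_*+\cE(t)\leq L^{-\alpha+\eps},\qquad s_n(t)=o(1),\qquad 0\leq t\leq T.
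\end{equation}
The controls lie in a compact subset of $C^\infty$ that does not depend on $n$ or $N$.
\end{proposition}

\begin{proof}
At each level, apply Lemma~\ref{lem:linear}(b) with $\eps'=\eps/4$, obtaining $E_n$ and $\cB_n$. Only $M$ different operators occur. In this proof, constants may depend on $C_1$. Let $\eps_*=L^{-\alpha+\eps/4}$.

Let $\mathcal K$ be the set of tuples $(b_1,\dots,b_N)$ such that $b_n$ is smooth, $E_n$-valued and supported in $I_2$, with
\[
\|\pa_x^ib_n\|_*\leq2(B_i+2B_{i+2}+B_{i+4})L^{\eps/4}\eps_*\qquad\text{for all }i\geq0.
\]
This is a compact convex subset of $C^\infty$, and its elements are controls when $L$ is large.

For $b\in\mathcal K$, let $f_n$ be the forcing \eqref{eq:f} at level $n$ for the corresponding solution, and put $m_n(t)=\sup_{s\leq t}\tn{f_n}_s$. Take a continuous $\vartheta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The truncated forcing $\hat f_n=\vartheta(m_n/\eps_*)f_n$ satisfies $\tn{\hat f_n}\leq2\eps_*$. It depends continuously on $b$, by Theorem~\ref{thm:smooth}. Therefore
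\[
b\longmapsto\bigl((1-\pa_x^2)^2\cB_n\hat f_n\bigr)_{n\leq N}
\]
maps $\mathcal K$ continuously into itself. By the Schauder--Tychonoff theorem, it has a fixed point. For this point, $a(0)=\cB_n\hat f_n$ at level $n$.

As long as $m_n(t)\leq\eps_*$, we have $f_n=\hat f_n$ on $[0,t]$. Lemma~\ref{lem:linear}(b) then gives $\|a\|_*\leq2L^{-\alpha+\eps/2}$ on $[0,t]$. Lemma~\ref{lem:energy}, with $\eta=\eps/(4C_1)$, gives $\cE\leq CL^{-\alpha+3\eps/4}$ there. By \eqref{eq:res}, \eqref{eq:interp} and Lemma~\ref{lem:eqa},
\[
m_n(t)\leq CL^{-\alpha}+C(\sigma+TL^{-1})L^{-\alpha+\eps}+CL^{-2\alpha+2\eps}\leq\eps_*/2.
\]
Since $m_n$ is continuous and $m_n(0)=0$, these bounds hold on all of $[0,T]$. The claim about $s_n$ follows from \eqref{eq:S1}.
\end{proof}

\subsection{Transfer of the breakdown}
From now on, $u$ is the solution of Proposition~\ref{prop:quiet}. Let $\tu$ be the smooth solution whose data are obtained from \eqref{eq:data} by deleting the summand $n=N$ and keeping all the other controls. Tildes mark quantities associated with $\tu$. Define
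\[
S_n(\tau)=(\widetilde s_n-s_n)(\tau\log L),\qquad \widehat S_n=\int_0^\infty e^{-k\mu\tau}S_n(\tau)\dd\tau.
\]
Note that $\tau$ is the time variable of level $n-1$.

\begin{proposition}\label{prop:transfer}
There is $\delta>0$, independent of $C_1$, with the following property. Let $c_1>0$, and let $L$ be large depending on $c_1$ and $C_1$. If $1\leq n<N$ and $\widehat S_{n+1}\geq c_1$, then $\widetilde s_n\geq\delta$ on $[T_0,T]$.
\end{proposition}

\begin{proof}
We work at level $n$. The constants in this proof do not depend on $c_1$. Let
\[
d=Z(\widetilde\psi-\psi),\qquad\Phi(t)=\int_0^t(\widetilde F-F)\dd\tau,\qquad V=\Phi_z.
\]
By Lemma~\ref{lem:eqa}, $|\pa_x^i\Phi|+|\pa_x^iV|\leq C_itL^{-\alpha-i}$. Moreover, $\cJ d=\widetilde a-a$ vanishes at $t=0$ and satisfies
\begin{equation}\label{eq:d}
(\pa_t-\cL)\cJ d=\cJ\bigl(\Phi_t-2\cN(\psi^w,d)\bigr)+\widetilde f'-f'.
\end{equation}

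\emph{Step 1: the far field.} We claim that, for $x\in I_0$ and $t\leq T$,
\begin{equation}\label{eq:far}
\iint K(x-y)\bigl(1-Z_1(y)\bigr)(\tom-\omega)\Theta\dd y\dd z=L\lambda^{\beta-1}K(x)\bigl(S_{n+1}(t)+o(1)\bigr).
\end{equation}
Here $LK(x)\simeq L^{-\alpha}$. By \eqref{eq:R1}, the terms $\omega^{>n+1}$ contribute $O(L^{-\alpha}\lambda^{2(\beta-1)})$. By \eqref{eq:R3} and \eqref{eq:R1}, the terms $\omega^{\leq n}$ contribute $O(TL^{-1-\alpha/2})$ from $|y|\leq\lambda L/4$ and $O(L^{-\alpha}\lambda^{-\alpha})$ from the complement. All of these are $o(L^{-\alpha}\lambda^{\beta-1})$, because $1-\beta<\alpha$.

Next apply \eqref{eq:R4} at level $n+1$. Up to $o(L\lambda^{\beta-1})$ in $L^1$ over a period, $\omega^{n+1}$ is concentrated on $\lambda^{-1}I_4$ and its translates by the period. On $\lambda^{-1}I_4$, we have $Z_1=0$ and $K(x-y)=K(x)(1+o(1))$. On the other translates, the kernels sum to $o(K(x))$. The same statements hold for $\tom$, and \eqref{eq:far} follows from the definition of $s_{n+1}$.

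\emph{Step 2: the unstable wave.} Define $W=(1+k^2)^{-2}\re(e^{ikx}\widehat W)$, where
\[
\widehat W(x,t)=-ik\sigma\chi_1(x)e^{-k^\alpha t}\int_0^te^{-ik(t-\tau)\cA}\cA_{V(x,\tau)}\Theta\dd\tau.
\]
Then $\|\pa_x^i\widehat W\|_*\leq C_i\sigma L^{-\alpha-i}e^{\gamma t}$. Note that $2\cN(\psi^w,\Phi)=\cA_V\psi^w_x+O(\sigma TL^{-\alpha-1})$, and that $\chi=1$ on the support of $W$. Using \eqref{eq:WKB}, we get
\begin{equation}\label{eq:W}
\|(\pa_t-\cL)W+2\cJ\cN(\psi^w,\Phi)\|_*\leq C\sigma TL^{-\alpha-1}e^{\gamma t}.
\end{equation}
By \eqref{eq:far} and an integration by parts in $z$,
\[
\int_0^1V(x,\tau)\Theta'\dd z=-L\lambda^{\beta-1}K(x)\int_0^\tau\bigl(S_{n+1}+o(1)\bigr)\dd\tau'.
\]
Insert this, \eqref{eq:spec} and \eqref{eq:probe} into the formula for $\widehat W$. The remainder in \eqref{eq:spec} contributes at most $C\sigma L^{-\alpha}e^{(k/2-k^\alpha)t}$. Thus, for $\sqrt{\log L}\leq t\leq T$, uniformly in $x$ and in the norm of $Y$,
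\begin{equation}\label{eq:Wasym}
\widehat W=A(t)\bigl(\chi_1(x)(x/L)^{-1-\alpha}\phi_*+o(1)\bigr),\qquad A(t)=\sigma L^{-\alpha}\lambda^{\beta-1}\widehat S_{n+1}e^{\gamma t}.
\end{equation}
Here $\phi_*$ is a fixed nonzero multiple of $\phi_c$. For earlier times, $\|W\|_*\leq L^{-\alpha}$. So, for all $t\leq T$,
\begin{equation}\label{eq:Abounds}
\|W\|_*\leq CA+L^{-\alpha},\qquad \sigma L^{-\alpha-\eps}e^{\gamma t}\leq A(t)\leq\sigma L^{-\alpha}e^{\gamma t}.
\end{equation}
Let $\delta_0\in(0,1)$ be a small constant, and define $t_*$ by $A(t_*)=\delta_0$. Then $t_*=(\frac{3\alpha}{2\gamma}+o(1))\log L<T_0$.

\emph{Step 3: the wave dominates up to time $t_*$.} We use a bootstrap of the type introduced by Guo and Strauss \cite{GS}. Let $e=\cJ(d-\Phi)-W$, so that $e(0)=0$. Suppose that $\|e\|_*\leq A$ up to some time $t\leq t_*$. Put $\eta=\eps/C_0$; then $\eta<\gamma$ and $e^{\eta T_0}=L^\eps$. By \eqref{eq:quiet}, \eqref{eq:Abounds} and Lemma~\ref{lem:energy},
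\[
\|\widetilde a\|_*\leq C(A+L^{-\alpha+\eps}),\qquad \widetilde\cE\leq C(A+L^{-\alpha+2\eps}).
\]
Consequently,
\[
\|(d-\Phi)_z\|_\ul\leq CL^{-\alpha+2\eps}e^{\gamma t},\qquad\|\cJ(d-\Phi)\|_*=\|W+e\|_*\leq C\sigma L^{-\alpha}e^{\gamma t}.
\]
Applying \eqref{eq:interp} with $\varsigma=\sigma^{1/6}$, we find
\[
\|\cJ\cN(\psi^w,d-\Phi)\|_*\leq C\sigma^{7/6}L^{-\alpha+2\eps}e^{\gamma t}.
\]
We also have $\|\cL\cJ\Phi\|_*\leq CTL^{-\alpha-1}$, and \eqref{eq:f} gives
\[
\tn{f'}_t+\tn{\widetilde f'}_t\leq C\bigl(TL^{-\alpha-1+2\eps}e^{\gamma t}+L^{-2\alpha+4\eps}+A^2\bigr).
\]
Our choice of $\eps$ ensures that $5\eps<\min\{1-\alpha/2,\alpha/12\}$. Combining these estimates with \eqref{eq:d} and \eqref{eq:W}, we obtain
\[
\tn{(\pa_t-\cL)e}_t\leq C\sigma L^{-\alpha-3\eps}e^{\gamma t}+CA(t)^2.
\]
Lemma~\ref{lem:linear}(a), with $\kappa=\gamma+\eta<2\gamma$, and \eqref{eq:Abounds} now yield
\begin{equation}\label{eq:e}
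\|e(t)\|_*\leq C\bigl(L^{-\eps}+A(t)\bigr)A(t).
\end{equation}
For small $\delta_0$, this improves the assumed bound. Hence \eqref{eq:e} holds on $[0,t_*]$.

\emph{Step 4: the wave dissipates energy.} Fix a real function $G\in C_c^\infty(Q_0)$ with $\int G\dd x=0$ for each $z$, and with $c_2=\iint e^{ikx}\phi_*G\neq0$. Let $t_*-1\leq t\leq t_*$, and let $y$ lie in the middle half of $I_0$. Pair the identity $\widetilde a=a+\cJ\Phi+W+e$ with $(1-\pa_x^2)^2G(\cdot-y,z)$. By \eqref{eq:quiet}, \eqref{eq:Wasym} and \eqref{eq:e},
\[
\iint\widetilde\psi(x,z,t)\,G(x-y,z)\dd x\dd z=A(t)\Bigl((y/L)^{-1-\alpha}\re(c_2e^{iky})+O(\delta_0)+o(1)\Bigr).
\]
Since $G$ has zero horizontal mean, the square of the left side is at most $C\int_{y-1}^{y+1}\Gamma[\tu]\dd x$. Fix $\delta_0$ small enough, and integrate in $y$ and $t$. We obtain
\[
\int_0^{t_*}\!\!\int_{I_0}\Gamma[\tu]\dd x\dd t\geq c\,\delta_0^2L.
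\]
By \eqref{eq:S2}, $\widetilde s_n\geq c\,\delta_0^2/5$ on $[T_0,T]$. Neither $c$ nor $\delta_0$ depends on $c_1$ or $C_1$.
\end{proof}

We can now fix the parameters. Decrease $\delta$ so that $\delta\leq\bar\chi\int U_n^2$. Suppose that $2\leq n\leq N$ and that $\widetilde s_n\geq\delta$ on $[T_0,T]$. By Lemma~\ref{lem:signal} and \eqref{eq:quiet}, we have $S_n\geq-o(1)$ on $[0,C_1]$ and $S_n\geq\delta-o(1)$ on $[C_0,C_1]$. Also $|S_n|\leq C$ everywhere. Hence
\[
k\mu\,\widehat S_n\geq\delta e^{-k\mu C_0}-Ce^{-k\mu C_1}-o(1).
\]
Choose $C_1$ so large that $\widehat S_n\geq c_1:=\delta e^{-k\mu C_0}/(2k\mu)$ for large $L$. Proposition~\ref{prop:transfer} then gives $\widetilde s_{n-1}\geq\delta$ on $[T_0,T]$. The induction starts at $n=N$, by Lemma~\ref{lem:signal}, since $\tom^N=0$. Using \eqref{eq:S1}, we can fix $L$, independently of $N$, so that
\begin{equation}\label{eq:separate}
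\frac1L\iint Z\,(u-\tu)(x,z,T)\,\Theta_n'(z)\dd x\dd z\geq\frac\delta2\qquad\text{at every level }1\leq n<N.
\end{equation}

\subsection{Regularity at positive times and conclusion}\label{subsec:end}
We return to the original variables. Constants may now depend on $L$, but not on $N$. It remains to show that the small scales, about which we have assumed nothing after time $\ell_n^\alpha T$, cannot concentrate again.

\begin{lemma}\label{lem:decay}
The solutions with data \eqref{eq:data} satisfy \eqref{eq:typeI}, uniformly in $N$ and the controls. Moreover, $\omega$ and $u_x$ are uniformly bounded in $X_{p_*}$ for $t\geq1$.
\end{lemma}

\begin{proof}
Let $t_1=\ell_1^\alpha$. Apply \eqref{eq:R2} at the level $n$ with $\ell_{n+1}^\alpha<t\leq\ell_n^\alpha$. It gives
\[
X(t):=\int_0^t\|u\|_\infty\dd s\leq Ct^{1/\alpha},\qquad 0<t\leq t_1.
\]
Let $B$ be a smooth even function with $B=1$ on $[-1,1]$, $B'<0$ on $(1,\infty)$, and $B(y)=y^{-2}$ for $y\geq2$. Then $|\La B|\leq CB$. Also $\La B>0$ near $[-1,1]$, while $|yB'|\geq cB$ outside any neighborhood of this interval. So there are constants $C_2,c>0$ such that
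\[
\La B+C_2|yB'|\geq cB.
\]
Fix $n$, and set
\[
R(t)=13\lambda^{-n}+X(t)+(\alpha C_2t)^{1/\alpha},\qquad m(t)=\exp\Bigl(-c\int_0^tR^{-\alpha}\dd s\Bigr).
\]
We have $R'\geq\|u\|_\infty+C_2R^{1-\alpha}$ and $|B'|\leq|yB'|$. Therefore $m(t)B(x/R(t))$ is a supersolution of \eqref{eq:passive}, and so is the sum of its integer translates. This sum is at most $Cm(t)$ for $t\leq t_1$, and it is at least $1$ on the support of $\omega^n(0)$ at $t=0$. Since $R^\alpha\leq C(\ell_n^\alpha+t)$, the comparison principle gives, for some $c'>0$,
\[
\|\omega^n(t)\|_\infty\leq C\ell_n^{-\beta}(\ell_n^\alpha/t)^{c'},\qquad 0<t\leq t_1.
\]
As $\|\omega^n\|_1\leq C\ell_n^{1-\beta}$, we deduce that
\[
\|\omega^n(t)\|_{p_*}\leq\|\omega^n\|_1^\beta\|\omega^n\|_\infty^{1-\beta}\leq C(\ell_n^\alpha/t)^{c'(1-\beta)}.
\]
Thus, for a small constant $c''$, the levels with $\ell_n^\alpha\leq c''t$ have total $L^{p_*}$ norm at most $\eps_1/2$ at time $t$. The sum of the other levels is bounded by $Ct^{-\beta/\alpha}$. Apply Lemma~\ref{lem:smoothing}(b) with $p=p_*$, $t_0=t$, and $\tau$ a small multiple of $t$. At all times after $2t$, it gives $\|\omega\|_{X_{p_*}}+t^{1/\alpha}\|u_x\|_{X_{p_*}}\leq Ct^{-\beta/\alpha}$. This proves the lemma.
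\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NU}]
Denote by $u^N$ and $\tu^N$ the two smooth solutions constructed above. Along a diagonal subsequence, each control $b_n$ converges in $C^\infty$ as $N\to\infty$. Let $u_0$ be the infinite sum in \eqref{eq:data}, formed with the limiting controls. It is smooth for $x\neq0$, and $|\omega_0|\leq C|x|^{-\beta}$.

The $n$th summand has $\W^p$ norm at most $C\ell_n^{1/p-\beta}$, which is summable for $p<p_*$. Hence both $u^N(0)$ and $\tu^N(0)$ converge to $u_0$ in $\W^p$ for every such $p$. By Lemma~\ref{lem:decay}, the hypotheses of Lemma~\ref{lem:compact} hold for $2/\alpha<p<p_*$, because $t^{1/(\alpha p)-\beta/\alpha}\to0$ as $t\to0$. Along a further subsequence, we obtain limits $u$ and $\tu$. They are solutions in $\W^p$ for all $1<p<p_*$, they have data $u_0$, and they satisfy \eqref{eq:typeI}.

Finally, \eqref{eq:separate} passes to the limit. Therefore $u(\ell_n^\alpha T)\neq\tu(\ell_n^\alpha T)$ for every $n\geq1$.
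\end{proof}

\end{document}
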